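\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Uniform stabilization of the cubic wave equation]
{On the necessity of the multiplier condition for uniform stabilization of the cubic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regions of the three-dimensional torus from which the defocusing cubic wave equation can be stabilized with constants independent of the initial data. An open set supports such a damping, of Gevrey class, if and only if its complement admits a multiplier, that is, a vector field with positive definite symmetric gradient. When there is no multiplier, we construct solutions of the unforced equation which keep almost all of their energy for an arbitrarily long time. They consist of wave packets which hold one another inside the undamped set by resonant four-wave collisions. In particular, the geometric control condition does not suffice, which answers a question of Joly and Laurent \cite{JL13}, and no finite union of disjoint balls suffices.
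\end{abstract}

\maketitle

\section{Introduction}
Consider the defocusing cubic wave equation with a localized damping on the torus $\T=(\R/2\pi\Z)^3$:
\begin{align}\label{NLW}
u_{tt}-\Delta u+u+u^3+a(x)u_t=0,\qquad x\in\T,
\end{align}
with real initial data in $H^1(\T)\times L^2(\T)$. The damping $a$ is smooth and non-negative, and $Z:=\{a=0\}$ is the undamped set. It is classical that solutions are global, that smooth data give smooth solutions, and that the energy
\begin{align*}
E(t):=\int_{\T}\Big(\frac12\big(u_t^2+|\nabla u|^2+u^2\big)+\frac14u^4\Big)dx
\end{align*}
satisfies $E'=-\int a u_t^2\,dx$.

We say that $a$ is \emph{uniformly stabilizing} if there are $C,c>0$ such that every solution, whatever its size, obeys
\begin{align}\label{UD}
E(t)\leq Ce^{-ct}E(0),\qquad t\geq0.
\end{align}
A smooth vector field $X:\T\to\R^3$ is a \emph{multiplier} for a compact set $K\subset\T$ if
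\begin{align*}
\nabla X(x)(\theta,\theta):=\sum_{i,j}\partial_iX_j(x)\theta_i\theta_j>0\qquad\text{for all } x\in K,\ \theta\in S^2.
\end{align*}
The existence of a multiplier is usually regarded as a convenient sufficient condition for decay. Our purpose is to show that, for (\ref{UD}), it is also necessary. For the necessity we assume that
\begin{align}\label{Gev}
\sum_{n\in\Z^3}e^{|n|^\gamma}|\hat a(n)|<\infty\qquad\text{for some }\gamma\in(\tfrac12,1).
\end{align}
This holds in the Gevrey classes of order less than two, so it allows cutoff functions.

\begin{theorem}\label{main}
The following statements hold.
\begin{enumerate}[(i)]
\item If $Z$ admits a multiplier, then $a$ is uniformly stabilizing.
\item Assume (\ref{Gev}), and assume that some compact subset of the interior of $Z$ admits no multiplier. Then, for every $T>0$ and $\varepsilon\in(0,1)$, equation (\ref{NLW}) has a smooth solution with $E(T)>(1-\varepsilon)E(0)$. In particular, $a$ is not uniformly stabilizing.
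\end{enumerate}
\end{theorem}

The two parts do not cover the borderline case in which the obstruction to a multiplier involves $\partial Z$. In terms of the region where damping is allowed, they give an exact criterion.

\begin{corollary}\label{cor}
Let $\mathcal O\subset\T$ be open. There exists a uniformly stabilizing damping which satisfies (\ref{Gev}) and is compactly supported in $\mathcal O$ if and only if $\T\setminus\mathcal O$ admits a multiplier.
\end{corollary}

For the linear equation the corresponding problem has long been understood. By the work of Ralston \cite{Ral}, Rauch and Taylor \cite{RT}, and Bardos, Lebeau and Rauch \cite{BLR}, exponential decay is equivalent to the \emph{geometric control condition} (GCC): every geodesic of some fixed length meets $\{a>0\}$. This is a weaker requirement than the existence of a multiplier; see Miller \cite{Mil} for a comparison.

For semilinear equations, Zuazua \cite{Zua} obtained decay with constants independent of the data, for superlinear nonlinearities, when the damping acts near the boundary of a domain. He used the multiplier method, and part (i) is an adaptation of his argument, with general vector fields as in Yao \cite{Yao}. Dehman, Lebeau and Zuazua \cite{DLZ} treated general subcritical nonlinearities, with constants depending on the energy. The work closest to ours is that of Joly and Laurent \cite[Theorem 1.1]{JL13}. For (\ref{NLW}) it states that, under the GCC, for each $E_0$ there are $C,c>0$ such that (\ref{UD}) holds whenever $E(0)\leq E_0$. They observed that the rate $c$ could be made independent of $E_0$, and they left as an open problem whether $C$ can then be independent of $E_0$ as well. The decay results in \cite{Lau} for the critical equation and in \cite{JL20} without geometric control also concern bounded sets of data. To our knowledge, the literature contains no necessary condition for (\ref{UD}) beyond the GCC.

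The proof of part (ii) has four stages. The absence of a multiplier yields, by duality, a stationary one-dimensional varifold (cf.\ \cite{AA}) in the undamped set. We turn it into an almost steady gas with finitely many velocities and binary collisions, in the spirit of Broadwell \cite{Bro}. Next we realize the collisions as resonant interactions of wave packets, which we switch on and off by a large potential. Finally, we replace the potential by many weak waves of lower frequency and negligible energy. Thus no force is applied, and all of the steering is encoded in the initial data.

Several tools come from elsewhere. Energy exchange between resonant waves and its dependence on phase matching are classical in nonlinear optics \cite{ABDP}, and chains of resonant quartets were used in \cite{CKSTT} to move energy in frequency space. Our use of the Wiener algebra in geometric optics follows \cite{JMR,CDS}, and the Gevrey norm with a shrinking radius follows \cite{LO}.

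In what follows, vectors of $\R^4$ are written $\kappa=(\omega,k)$ with $k=(k^1,k^2,k^3)$. We put $Q(\kappa)=\omega^2-|k|^2$, with bilinear form $\langle\cdot,\cdot\rangle$, and $\mathbf e=(0,0,0,1)$. A nonzero $\kappa$ is \emph{null} if $Q(\kappa)=0$, and then $\theta_\kappa=k/\omega\in S^2$ is its \emph{direction}. The set of null vectors with $\omega>0$ is denoted by $\cL$. The letter $C$ stands for constants whose value may vary.

Section \ref{sec-2} contains the proof of Theorem \ref{main}. In section \ref{sec-ex} we apply it to three geometries, and in section \ref{sec-dis} we comment on the mechanism and on some remaining questions. Two approximation results stated in section \ref{sec-2} are proved in the appendix.

\bigskip

\section{Proof of Theorem \ref{main}}\label{sec-2}
We start with part (i), which is short. Let $X$ be a multiplier for $Z$. There are $c>0$ and an open set $U\supset Z$ on which $\nabla X(\theta,\theta)\geq c$, and $a$ is bounded below outside $U$. Hence $\nabla X(\theta,\theta)+C_1a\geq c$ on $\T\times S^2$ for some $C_1>0$, and so $\dv X+3C_1a\geq3c$. Put
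\begin{align*}
\psi=C_1a-\frac c2,\qquad \phi=\frac12\dv X+\psi,\qquad \mathcal M=X\cdot\nabla u+\phi u.
\end{align*}
By density we may assume that $u$ is smooth. Multiplying (\ref{NLW}) by $\mathcal M$ gives
\begin{align*}
&-\frac{d}{dt}\int u_t\mathcal M-\int au_t\mathcal M\\
&\quad=\int\Big[\nabla X(\nabla u,\nabla u)+\psi\big(|\nabla u|^2-u_t^2\big)
+\big(\tfrac14\dv X+\psi\big)u^4+\big(\psi-\tfrac12\Delta\phi\big)u^2\Big]\\
&\quad\geq cE-C_1\int au_t^2-C\int u^2.
\end{align*}
We have $\int\mathcal M^2\leq CE$ and, thanks to the quartic term, $\int u^2\leq CE^{1/2}$. Integrating in time and using the energy identity, we obtain
\begin{align*}
tE(t)\leq\int_0^tE\,dt'\leq C_2E(0)+C_2tE(0)^{1/2}.
\end{align*}
Therefore $E(4C_2)\leq\frac12E(0)$ whenever $E(0)\geq16C_2^2$.

Along a geodesic of direction $\theta$ which stays in $U$, the bounded quantity $\theta\cdot X$ increases at a rate at least $c$. So the GCC holds, and the theorem of Joly and Laurent quoted above gives (\ref{UD}) for $E(0)\leq16C_2^2$. The two estimates together prove (i).

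We turn to part (ii). From now on its hypotheses are in force, and $T$ and $\varepsilon$ are fixed.

\subsection{A gas which stays in the undamped set}
A \emph{quartet} consists of $\kappa_1,\dots,\kappa_4\in\cL$ with distinct directions and $\kappa_1+\kappa_2=\kappa_3+\kappa_4$. Its \emph{reaction vector} $(R_\kappa)_{\kappa\in\cL}$ equals $-1$ at $\kappa_1,\kappa_2$, equals $1$ at $\kappa_3,\kappa_4$, and vanishes elsewhere. We call $\kappa$ \emph{odd} if $k^3$ is a quotient of two odd integers. This condition will prevent the cubic term from creating low frequencies.

The first lemma says that collisions can approximately produce any change which conserves energy and momentum.

\begin{lemma}\label{lem-inv}
There is a countable dense set $\cN\subset\cL$ of odd vectors with distinct directions, having the following property. If $c:\cN\to\R$ is finitely supported, $\sum c_\kappa\kappa=0$ and $\eta>0$, then some finite linear combination $c'$ of reaction vectors of quartets in $\cN$ satisfies $\sum\omega|c_\kappa-c'_\kappa|<\eta$.
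\end{lemma}

\begin{proof}
For $d=(d_0,\mathbf d)$ with $Q(d)<0$, let
\begin{align*}
\Sigma_d=\{p\in\cL:p+d\in\cL\}=\{p\in\cL:2\langle p,d\rangle=-Q(d)\}.
\end{align*}
This is a transversal section of $\cL$, hence a smooth surface depending continuously on $d$. Call $d$ \emph{regular} if moreover it is not a multiple of $\mathbf e$. Since $\cL$ contains no piece of a two-dimensional plane, the coordinate $k^3$ is then not constant on any open subset of $\Sigma_d$. So every such subset contains a curve on which $k^3$ is a fixed quotient of odd integers. If $d$ is a difference of odd vectors, then $p$ and $p+d$ are both odd on this curve. Their directions differ from each other and depend injectively on $p$.

We can thus build $\cN$ by a countable induction, adding at each step a point or a pair $p,p+d$ with new directions. We arrange that $\cN$ is dense in $\cL$ and that, for each regular $d\in\cN-\cN$, the set $\{p:p,p+d\in\cN\}$ is dense in $\Sigma_d$.

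By the Hahn--Banach theorem, it suffices to show that a function $\varphi:\cN\to\R$ with $|\varphi(\kappa)|\leq\omega$, which annihilates all reaction vectors, is linear. If $\kappa,\kappa'\in\cN$ and $d=\kappa'-\kappa$ is regular, then
\begin{align}\label{inv}
\varphi(\kappa')-\varphi(\kappa)=\varphi(p+d)-\varphi(p)\qquad\text{whenever } p,p+d\in\cN.
\end{align}
The surface $\Sigma_d$ contains $p=\frac12(|\mathbf d|-d_0)(1,-\mathbf d/|\mathbf d|)$, for which the frequencies of $p$ and $p+d$ add up to $|\mathbf d|$. Hence $|\varphi(\kappa')-\varphi(\kappa)|\leq|k'-k|$. Passing through an intermediate point, we get this bound for all pairs in $\cN$. So $\varphi$ extends continuously to $\cL\cup\{0\}$, with $\varphi(0)=0$.

By (\ref{inv}) and density, $\varphi(p+d)-\varphi(p)$ is constant on each $\Sigma_d$. Consequently, for $\kappa_1,\kappa_2\in\cL$ with distinct directions, $\varphi(\kappa_1)+\varphi(\kappa_2)$ depends only on $P=\kappa_1+\kappa_2$. Call it $H(P)$. For $P=(P_0,\mathbf P)$ with $\mathbf P\neq0$,
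\begin{align*}
H(P)=\varphi(p_+)+\varphi(p_-),\qquad p_\pm=\tfrac12(P_0\pm|\mathbf P|)(1,\pm\mathbf P/|\mathbf P|).
\end{align*}
Letting $\kappa_1$ and $\kappa_2$ become parallel, we see that $\varphi$ is additive on each ray, hence homogeneous. Thus $H$ is linear on the positive span of any two null vectors. Any two points of the cone $\{P_0>|\mathbf P|\}$ lie in such a span, so $H$ is linear, and so is $\varphi$.
\end{proof}

\begin{lemma}\label{lem-gas}
For each $\eta>0$ there are a finite set $\mathcal J\subset\cN$, quartets in $\mathcal J$ with reaction vectors $R^1,\dots,R^I$, and functions $f_\kappa\geq0$ and $\sigma_i$ in $C_c^\infty(\intr Z)$, such that $\sum_{\kappa\in\mathcal J}\omega f_\kappa$ has mean value one and
\begin{align*}
\sum_{\kappa\in\mathcal J}\omega\|e_\kappa\|_\infty\leq\eta,\qquad\text{where}\quad e_\kappa:=\sum_i\sigma_iR^i_\kappa-\theta_\kappa\cdot\nabla f_\kappa.
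\end{align*}
\end{lemma}

\begin{proof}
Let $K\subset\intr Z$ be a compact set without a multiplier. The functions $\nabla X(x)(\theta,\theta)$ form a subspace of $C(K\times S^2)$ which misses the open cone of positive functions. Hence they are annihilated by a probability measure $\mu$, which we may take even in $\theta$. Let $\rho\geq0$ be a smooth function of mean value one, with $K+\operatorname{supp}\rho\subset\intr Z$. Then
\begin{align*}
\int(1,\theta)\,\theta\cdot\nabla\rho(x-x')\,d\mu(x',\theta)=0\qquad\text{for all }x.
\end{align*}
Partition $S^2$ into finitely many Borel sets $S_\kappa$, indexed by elements of $\cN$, with $|\theta-\theta_\kappa|\leq\eta'$ on $S_\kappa$. Define
\begin{align*}
f_\kappa(x)=\frac1\omega\int_{K\times S_\kappa}\rho(x-x')\,d\mu(x',\theta).
\end{align*}
Then $\sum(\theta_\kappa\cdot\nabla f_\kappa)\kappa=O(\eta')$ uniformly in $x$.

Fix four linearly independent elements of $\cN$. By changing the vector $(\theta_\kappa\cdot\nabla f_\kappa(x))_\kappa$ by $O(\eta')$ in these four components, we obtain $c(x)$, smooth and supported in $\intr Z$, with $\sum c_\kappa(x)\kappa=0$. Choose $\eta'$ small. The values of $c$ span a finite-dimensional space. It remains to expand $c(x)$ in a basis of this space and to apply Lemma \ref{lem-inv} to each basis vector. We set $f_\kappa=0$ for the new vectors which appear.
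\end{proof}

Now we pass to finitely many particles. A \emph{line} $\ell$ is a vector $\kappa_\ell=(\omega_\ell,k_\ell)\in\cN$, of direction $\theta_\ell$, together with a path $x_\ell(t)=x_\ell(0)+t\theta_\ell$ in $\T$, $0\leq t\leq T$. A \emph{collision} is a point of $(0,T)\times\intr Z$, together with four lines through it whose vectors form a quartet, and an amount $\mu\neq0$. Other lines may pass through the same point.

A \emph{schedule} consists of finitely many distinct lines, finitely many collisions among them at distinct points, and \emph{positive} functions $N_\ell(t)$. At a collision, the four numbers $N_\ell$ involved jump by $\mu R_{\kappa_\ell}$. Otherwise $N_\ell'=-a(x_\ell)N_\ell$. The energy of the schedule is $\mathcal E(t)=\sum_\ell\omega_\ell N_\ell(t)$.

\begin{lemma}\label{lem-sch}
There is a schedule with $\mathcal E(T)>(1-\varepsilon)\mathcal E(0)$.
\end{lemma}

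\begin{proof}
Apply Lemma \ref{lem-gas} and put
\begin{align*}
b_\kappa=e^{T\|a\|_\infty}\Big(T\|e_\kappa\|_\infty+\frac{\eta}{\omega|\mathcal J|}\Big).
\end{align*}
We take $\eta$ so small that $\sum\omega b_\kappa\leq\varepsilon$. Let $h=T/n_0$, let $M>n_0$ be an integer, let $x_*\in\T$, and consider the finite subsets of $\T$
\begin{align*}
F_n=\Big\{x_*+h\sum_{\kappa\in\mathcal J}m_\kappa\theta_\kappa:\ m_\kappa\in\Z,\ |m_\kappa|\leq M-n\Big\},\qquad0\leq n\leq n_0.
\end{align*}
Note that $F_n-h\theta_\kappa\subset F_{n-1}$. From each $x\in F_0$ we launch one line for each $\kappa\in\mathcal J$, with $N_\ell(0)=f_\kappa(x)+b_\kappa$. For $0<n<n_0$, let $i(n)\in\{1,\dots,I\}$ be congruent to $n$ modulo $I$. At each point $(nh,x)$ with $x\in F_n$ and $\sigma_{i(n)}(x)\neq0$, we place a collision with the quartet number $i(n)$ and the amount $Ih\sigma_{i(n)}(x)$.

Let $\ell$ have vector $\kappa$, and put $D(t',t)=\exp(-\int_{t'}^ta(x_\ell))$. If $x_\ell(nh)\in F_n$, then $x_\ell(jh)\in F_j$ for all $j\leq n$. So, for $t\leq nh$, the jumps of $N_\ell$ form a Riemann sum, and
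\begin{align*}
N_\ell(t)&=D(0,t)N_\ell(0)+\int_0^tD(t',t)(\theta_\kappa\cdot\nabla f_\kappa+e_\kappa)(x_\ell(t'))\,dt'+o(1)\\
&=f_\kappa(x_\ell(t))+D(0,t)b_\kappa+\int_0^tD(t',t)e_\kappa(x_\ell(t'))\,dt'+o(1)
\end{align*}
as $h\to0$, uniformly in $\ell$, $M$ and $x_*$. Here we used $af_\kappa=0$. Fix $h$ so small that $N_\ell(t)>f_\kappa(x_\ell(t))$ for these $t$. A line which has left the sets $F_n$ has no further collisions. Hence all $N_\ell$ are positive.

It follows that $\mathcal E(T)\geq\sum_{x\in F_{n_0}}\sum_\kappa\omega f_\kappa(x)$. The mean value of the right-hand side over $x_*\in\T$ is $|F_{n_0}|$, while that of $\mathcal E(0)$ is at most $(1+\varepsilon)|F_0|$. Since $|F_0|$ grows at most polynomially in $M$, there is $M$ with $|F_{n_0}|>(1-\varepsilon^2)|F_0|$. Some $x_*$ then has the required property.
\end{proof}

We fix this schedule. After multiplying all $\kappa_\ell$ by a common odd integer, we may assume that each $k_\ell^3$ is an odd integer.

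\smallskip

\subsection{The profile equations}
By a \emph{spectrum} we mean a set $\cK=-\cK$ of null vectors such that:
\begin{enumerate}
\item $\cK$ lies in a finitely generated subgroup of $\R^4$;
\item $k^3$ is an odd integer for each $\kappa\in\cK$, so that $|\omega|\geq1$;
\item every null vector which is a sum of three elements of $\cK$ belongs to $\cK$.
\end{enumerate}
Let $\mathcal X$ be the space of families $A=(A_\kappa)_{\kappa\in\cK}$ of continuous functions on $\T$, with $A_{-\kappa}=\bar A_\kappa$ and $\|A\|=\sum\|A_\kappa\|_\infty<\infty$. For a real continuous potential $V(t,x)$, consider
\begin{align}\label{prof}
\Big(\partial_t+\theta_\kappa\cdot\nabla+\frac a2\Big)A_\kappa=-\frac{i}{2\omega}\Big(\sum_{\kappa_1+\kappa_2+\kappa_3=\kappa}A_{\kappa_1}A_{\kappa_2}A_{\kappa_3}+VA_\kappa\Big).
\end{align}
For $V=0$, this system results from inserting $u=\lambda^{1/2}\sum A_\kappa e^{i\lambda(k\cdot x-\omega t)}$ into (\ref{NLW}) and letting $\lambda\to\infty$. Solutions are understood in the integral form
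\begin{align}\label{Duh}
A(t)=U_V(t,0)A(0)+\int_0^tU_V(t,t')\,\mathcal T(A(t'))\,dt',
\end{align}
where $\mathcal T$ is the cubic term and $U_V$ is the propagator of the linear part, including $V$.

The operator $U_V$ translates each component and multiplies it by a function of modulus at most one. Also, $\mathcal T$ is Lipschitz on balls of $\mathcal X$. So Gronwall's inequality gives the following.

\begin{lemma}\label{lem-st}
For each $R$ there is $C$, independent of $V$, with this property. Suppose that $B\in C([0,T];\mathcal X)$, $\|B(t)\|\leq R$, and $B$ satisfies (\ref{Duh}) for the data $A(0)$ up to a defect of norm at most $\rho\leq1/C$. Then the solution $A$ exists on $[0,T]$, and $\|A(t)-B(t)\|\leq C\rho$.
\end{lemma}

Put $\cH(A)=\sum_{\omega>0}\omega^2\|A_\kappa\|_{L^2}^2$, which is lower semicontinuous on $\mathcal X$. We say that $(\cK,V)$ \emph{retains energy} if (\ref{prof}) has a solution on $[0,T]$, with finitely many nonzero components at $t=0$, such that
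\begin{align}\label{ret}
\cH(A(T))>(1-\varepsilon)\cH(A(0)).
\end{align}
A \emph{beam} of direction $v\in S^2$, where $v^3>0$, is a function
\begin{align}\label{beam}
g(x-tv)\exp\Big(-\int_0^ta(x-(t-t')v)\,dt'\Big),\qquad 0\leq g\in C(\T).
\end{align}
It is the intensity of a damped linear wave. A potential is \emph{admissible} if it is a finite sum of beams.

Let $\mathcal C$ be the set of null vectors with $k^3$ odd in the group generated by $\mathbf e$ and the $\kappa_\ell$. It is a spectrum, and it is invariant under the reflection $k^3\mapsto-k^3$. Part (ii) of Theorem \ref{main} is the combination of the next three statements.

\begin{proposition}\label{propA}
There is an admissible $V$ such that $(\mathcal C,V)$ retains energy.
\end{proposition}

\begin{proposition}\label{propB}
If $V$ is admissible and $(\mathcal C,V)$ retains energy, then $(\cK,0)$ retains energy for some spectrum $\cK$.
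\end{proposition}

\begin{proposition}\label{propC}
If $(\cK,0)$ retains energy, then (\ref{NLW}) has a smooth solution with $E(T)>(1-\varepsilon)E(0)$.
\end{proposition}

The last two are proved in the appendix.

\smallskip

\subsection{Steering the wave packets}
Here we prove Proposition \ref{propA}. We use the following form of the Riemann--Lebesgue lemma. Let $F$ and $H$ range over bounded, equicontinuous families of functions on subintervals of $[0,T]$, with $H$ bounded below by a positive constant. Then
\begin{align}\label{RL}
\int_{t_1}^{t_2}F(t)\exp\Big(i\nu\int_{t_1}^tH\Big)dt\to0\qquad\text{uniformly, as }|\nu|\to\infty.
\end{align}
To see this, take $\int H$ as the new variable.

\begin{proof}[Proof of Proposition \ref{propA}]
The parameters will be chosen in the order $r$, $v$, $\delta$, $G$, $\nu$, $\nu'$, $\eta$. The four lines of a collision $c$, located at $(t_c,x_c)$, are numbered $j=1,\dots,4$, and we set $\iota_1=\iota_2=1$, $\iota_3=\iota_4=-1$.

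\smallskip
(1) \emph{Geometry.}
Two distinct lines meet at finitely many times. Choose $r>0$ so that, for each collision, $3r<t_c<T-3r$, the damping vanishes within distance $3r$ of $x_c$, and each of the four lines meets no other line for $0<|t-t_c|\leq3r$. The points of these four lines at the times $t_c\pm r$ are called \emph{stations}.

Choose $v\in S^2$ with $v^3>0$, different from all $\theta_\ell$, and put $\alpha_\ell=\omega_\ell-v\cdot k_\ell>0$. We require that:
\begin{enumerate}[(a)]
\item $\gamma_c:=\sum_j\iota_j/\alpha_j\neq0$ for each collision;
\item the points $x_c-t_cv\in\T$ are distinct;
\item during $[0,T]$, the ray of direction $v$ through a station meets the lines only at that station.
\end{enumerate}
Almost every $v$ qualifies. Indeed, $\alpha_1+\alpha_2=\alpha_3+\alpha_4$, so (a) fails only if $\alpha_1\in\{\alpha_3,\alpha_4\}$. Condition (b) excludes finitely many $v$. So does (c): if the ray meets a given lift of $\ell$ to $\R^3$ at another time, then $v$ lies on a fixed straight line through $\theta_\ell$.

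The \emph{ray of $\ell$ with label $y\in\R^3$} is the translate of the line $\ell$, in space-time, by $(v\cdot y,y)$. At fixed time, $dx=(\alpha_\ell/\omega_\ell)\,dy$. The rays with $|y|\leq2\delta$ form the \emph{tube} of $\ell$. The station times of $\ell$ cut its tube into pieces. The pieces $|t-t_c|\leq r$ are called \emph{inner}, and the others \emph{outer}.

Let $\mathcal B_c$ be the space-time ball of radius $C_0\delta$ about the collision $c$. For $C_0$ large and $\delta$ small, $\mathcal B_c$ meets only the tubes of lines through $(t_c,x_c)$. Moreover, for $|t-t_c|\leq2r$, the four tubes of $c$ meet other tubes only inside $\mathcal B_c$. Distinct tubes with the same vector are disjoint. On $\mathcal B_c$ we use the coordinates
\begin{align*}
y=x-x_c,\qquad s=t-t_c-v\cdot y.
\end{align*}
The ray with label $y$ crosses $\{s=0\}$ at the point $y$. With $D_\ell=\partial_t+\theta_\ell\cdot\nabla$, we have $\omega_\ell D_\ell=\alpha_\ell\partial_s+k_\ell\cdot\nabla_y$.

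\smallskip
(2) \emph{A model with switched interactions.}
Let $G$ be large. To each collision we shall attach a number $\Lambda_c>0$, a smooth real function $\phi_c$ on $[0,\Lambda_c]$, and the \emph{window} $\mathcal B_c\cap\{0\leq\tau\leq\Lambda_c\}$, where $\tau=Gs$. We define functions $z_\ell$ on the tubes, and write $|z|^2=\sum_\ell|z_\ell|^2$. In the window of $c$, the four amplitudes of $c$ solve
\begin{align}\label{win}
\alpha_j\partial_\tau z_j+\frac1Gk_j\cdot\nabla_yz_j=-\frac{3i}2\Big[(2|z|^2-|z_j|^2)z_j+2e^{i\iota_j\phi_c(\tau)}P_j(z)\Big],
\end{align}
where
\begin{align*}
P_1=\bar z_2z_3z_4,\quad P_2=\bar z_1z_3z_4,\quad P_3=z_1z_2\bar z_4,\quad P_4=z_1z_2\bar z_3.
\end{align*}
Outside the windows of its own collisions, $z_\ell$ solves $(D_\ell+a/2)z_\ell=0$. Its initial value on the ray with label $y$ is $\zeta(y/\delta)(N_\ell(0)/\alpha_\ell)^{1/2}$. Here $\zeta$ is continuous, $0\leq\zeta\leq1$, $\zeta$ is supported in the unit ball, and $\zeta=1$ on a slightly smaller concentric ball.

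For $G=\infty$ the labels decouple, and (\ref{win}) is an ODE, for which
\begin{align*}
\partial_\tau(\alpha_j|z_j|^2)=6\iota_j\im\big(e^{i\phi_c}\bar z_1\bar z_2z_3z_4\big).
\end{align*}
In particular $\sum\alpha_j|z_j|^2$ is conserved, and solutions are global. We choose $\phi_c$ and $\Lambda_c$ in chronological order by looking at the label $y=0$. Define $\phi_c$ by the feedback law
\begin{align*}
e^{i\phi_c}\bar z_1\bar z_2z_3z_4=-i\operatorname{sign}(\mu)\,|z_1z_2z_3z_4|,
\end{align*}
where $\mu$ is the amount of $c$. The numbers $\alpha_j|z_j|^2$ then move in the direction $\mu R$, at a speed which is bounded below while they stay away from zero. Since the $N_j$ are positive before and after the collision, the amount $\mu$ is transferred in a finite time $\Lambda_c$. Thus $\alpha_\ell|z_\ell|^2=N_\ell$ for the label $y=0$. The functions $\phi_c$ are now fixed, and they do not depend on $\delta$ or $\zeta$.

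Where $\zeta(y/\delta)=1$, the evolution differs from that of the label $0$ only through the damping factors, which change by $O(\delta)$. Take $\zeta$ close to the indicator function of the unit ball, and then $\delta$ small. Lemma \ref{lem-sch} gives
\begin{align}\label{mod}
\sum_\ell\omega_\ell\alpha_\ell\int|z_\ell(T)|^2dy>(1-\varepsilon)\sum_\ell\omega_\ell\alpha_\ell\int|z_\ell(0)|^2dy.
\end{align}
For large finite $G$, integrate (\ref{win}) along the characteristics and compare with $G=\infty$ by Gronwall's inequality. The solution exists, is continuous, is supported in the labels $|y|\leq\delta+O(1/G)$, and its final values converge uniformly as $G\to\infty$. We fix $G$ so large that (\ref{mod}) still holds and the supports lie in the interior of the tubes.

Let $\chi_\ell$ be the indicator function of the windows of the collisions of $\ell$. On each piece of the tube, put
\begin{align*}
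\beta_\ell=G^{1/2}e^{-iK_\ell}z_\ell,\qquad D_\ell K_\ell=\frac{3G}{2\omega_\ell}(1-\chi_\ell)(2|z|^2-|z_\ell|^2).
\end{align*}
On an inner piece we take $K_\ell=0$ in the window, and on an outer piece at its initial time. Then, on each piece,
\begin{align}\label{beta}
\Big(D_\ell+\frac a2\Big)\beta_\ell=-\frac{3i}{2\omega_\ell}\Big[(2|\beta|^2-|\beta_\ell|^2)\beta_\ell+2\chi_\ell e^{i\iota_\ell\phi_c(Gs)}P_\ell(\beta)\Big].
\end{align}

\smallskip
(3) \emph{The switching potential.}
Let $d_c(s)$ be the distance from $s$ to $[0,\Lambda_c/G]$. Let $g_c(s)$ be a continuous function equal to $2G\gamma_c^{-1}\phi_c'(Gs)$ on this interval. On $\mathcal B_c$, the damping vanishes and $s$ is a function of $x-tv$. By (b), for small $\delta$ there are functions $W>0$ and $W_1$ of the form (\ref{beam}), the second with $g$ of arbitrary sign, such that $W=1+d_c(s)$ and $W_1=g_c(s)$ on each $\mathcal B_c$. For large $\nu$, the function
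\begin{align*}
V^0=\nu W+W_1
\end{align*}
is a beam.

On each piece of each tube we now choose a phase $\Theta_\ell$ with $D_\ell\Theta_\ell=V^0/2\omega_\ell$. For a collision $c$, there are linear forms $L_j$ on $\R^4$ with $L_j(1,\theta_j)=1/2\omega_j$ and $\sum\iota_jL_j=0$, because $\theta_1\neq\theta_2$. On the whole ball $\mathcal B_c$ we set
\begin{align*}
\Theta_j=\nu L_j(t-t_c,x-x_c)+\frac1{2\alpha_j}\int_0^s(\nu d_c+g_c)\,ds'+\frac{\iota_j}4\phi_c(0),
\end{align*}
and we continue along the rays of the inner piece. Then
\begin{align}\label{Phi}
\Phi_c:=\sum_j\iota_j\Theta_j=\phi_c(0)+\frac{\gamma_c}2\int_0^s(\nu d_c+g_c)\,ds'.
\end{align}
Thus $\Phi_c=\phi_c(Gs)$ in the window, and $e^{i\Phi_c}$ oscillates rapidly outside it.

On an outer piece we set
\begin{align*}
\Theta_\ell=\frac1{2\omega_\ell}\int V^0dt+\nu'\xi_\ell\cdot(x-x_\ell(t)),
\end{align*}
where the integral runs along the ray from the beginning of the piece, and $\nu'$ is large. The vectors $\xi_\ell\in\R^3$ are chosen as follows. Suppose that three lines have distinct directions and that $\kappa=\kappa_{\ell_1}+\kappa_{\ell_2}-\kappa_{\ell_3}$ is null. Then $\theta_\kappa$ differs from all three directions, since a sum or difference of two non-parallel null vectors never satisfies $Q=0$. We take the $\xi_\ell$ generic, so that for every such triple, no nonempty subcollection of
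\begin{align}\label{xi}
\xi_{\ell_1}\cdot(\theta_\kappa-\theta_{\ell_1}),\qquad\xi_{\ell_2}\cdot(\theta_\kappa-\theta_{\ell_2}),\qquad-\xi_{\ell_3}\cdot(\theta_\kappa-\theta_{\ell_3})
\end{align}
has sum zero.

At each station time of $\ell$, the function $e^{-i\Theta_\ell}\beta_\ell$ jumps by a factor $e^{-iJ}$, where $J$ is a continuous real function of the label. We shall produce these jumps by further beams.

\smallskip
(4) \emph{Phase corrections.}
We claim that, for each station of $\ell$, each continuous $J$ and each $\eta>0$, there is an admissible potential $V_*$ with these properties:
\begin{itemize}
\item it vanishes on all tubes and all balls $\mathcal B_c$, except on the tube of $\ell$ within time $r/2$ of the station;
\item on each ray of that tube, it is supported in a time interval of length $\eta$, and $\frac1{2\omega_\ell}\int V_*dt$ is within $\eta$ of $J$ modulo $2\pi$.
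\end{itemize}
The smallness of $\delta$ which is needed does not depend on $J$ or $\eta$.

Place the origin at the station, so that the rays of the tube are $x=\xi+t\theta_\ell$ with $|\xi|\leq4\delta$. Let $v'$ range over a small neighborhood of $v$ in $S^2$. The set of $p\in\R^3$ such that $p\cdot(\theta_\ell-v')=0$ for some such $v'$ has nonempty interior. Indeed, if $p\perp\theta_\ell-v$ and $p$ is not parallel to $v$, then $v'=v$ is a regular zero, and it persists for nearby $p$. The powers $(p\cdot\xi)^n$, with $p$ in an open set, span all polynomials (see, e.g., \cite{Pin}). So $J$ is uniformly approximated by a finite sum of polynomials $q(p\cdot\xi)$, each associated with a direction $v'$. Adding multiples of $2\pi$, we may assume that each of them is positive on any given bounded set.

Let $l$ be a fixed linear form on $\R^3$ with $l(\theta_\ell-v)=1$, and let $\varrho\geq0$ be a continuous function of integral one with very small support. For each term put
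\begin{align*}
g(x)=2\omega_\ell\,l(\theta_\ell-v')\,q(p\cdot x)\,\varrho(l(x)),
\end{align*}
and cut this function off outside a ball of radius $C\delta$. Since $a=0$ near the station, there is a beam of direction $v'$ which equals $g(x-tv')$ there, and which is carried by the rays through the support of $g$. Its integral along $x=\xi+t\theta_\ell$ equals $2\omega_\ell q(p\cdot\xi)$. On this ray it is supported arbitrarily close to the time $-l(\xi)$, if the neighborhood of $v$ and the support of $\varrho$ are small. The sum of these beams has the second property. The first follows from (c), for small $\delta$, because $v\neq\theta_\ell$. This proves the claim.

Let $V^1$ be the sum of these potentials over all stations, and let $V=V^0+V^1$. On each ray of $\ell$ define
\begin{align*}
B_\ell=e^{-i\Theta_\ell-iY_\ell}\beta_\ell,\qquad Y_\ell(t)=\frac1{2\omega_\ell}\int_0^tV^1dt'-\sum J,
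\end{align*}
where the sum is over the stations passed by time $t$. Then $B_\ell$ is continuous. Moreover $e^{-iY_\ell}=1+O(\eta)$ and $V^1=0$ wherever two tubes meet. Let $B_\kappa$ be the sum of the $B_\ell$ with $\kappa_\ell=\kappa$, and let $B_{-\kappa}=\bar B_\kappa$. The norm of $B$ in $C([0,T];\mathcal X)$ does not depend on $\nu$, $\nu'$ or $\eta$. By (\ref{mod}), $B$ satisfies (\ref{ret}), with both sides independent of these parameters.

\smallskip
(5) \emph{The defect.}
In view of Lemma \ref{lem-st}, it remains to make the defect of $B$ in (\ref{Duh}) arbitrarily small. We inspect the resonant products, up to complex conjugation. Those containing a pair of opposite vectors add up to $3(2|\beta|^2-|\beta_\ell|^2)B_\ell$, and they are accounted for by (\ref{beta}). The potential is accounted for by $D_\ell(\Theta_\ell+Y_\ell)=V/2\omega_\ell$. Since distinct vectors of the schedule have distinct directions, three kinds of terms remain.

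The first is the third harmonic $B_\ell^3$, which drives the component $3\kappa_\ell$. Its contribution to the defect is an integral along a ray of $\ell$. On each piece, up to a constant of modulus one and a damping factor, the integrand is a multiple of
\begin{align*}
\beta_\ell^3\exp\Big(-\frac{4i}{3\omega_\ell}\int V\,dt\Big).
\end{align*}
Apart from a fixed number of intervals of length $\eta$, we have $V=\nu W+W_1$ on the ray. By (\ref{RL}) the contribution is $o(1)+O(\eta)$ as $\nu\to\infty$, uniformly in $\nu'$.

The second kind consists of products of three inner pieces, necessarily of the same collision $c$, and supported in $\mathcal B_c$. Only the monomials $P_j$ are resonant; for instance, $Q(\kappa_1+\kappa_3-\kappa_2)=-4\langle\kappa_2,\kappa_3\rangle\neq0$. We have
\begin{align*}
P_j(B)=e^{-i\Theta_j}e^{i\iota_j\Phi_c}P_j(\beta)+O(\eta).
\end{align*}
In the window, this matches the last term of (\ref{beta}) up to $O(\eta)$. In the rest of $\mathcal B_c$, the factor $e^{-i\Theta_j}$ is cancelled, up to a constant, by the propagator along any ray of direction $\theta_j$. There $d_c>0$, and $s$ increases along the ray. We discard short intervals next to the window and apply (\ref{RL}) and (\ref{Phi}). The contribution is again $o(1)+O(\eta)$ as $\nu\to\infty$, uniformly in $\nu'$. Now we fix $\nu$.

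The third kind consists of products $B_{\ell_1}B_{\ell_2}\bar B_{\ell_3}$, with three distinct directions and a null vector $\kappa$ as in (\ref{xi}), in which at least one factor lies on an outer piece. A ray of direction $\theta_\kappa$ meets the intersection of the three tubes in a bounded number of intervals. On each of them, up to $O(\eta)$ and a constant of modulus at most one, the integrand has the form $F(t)e^{-i\nu'bt}$. Here $F$ belongs to a bounded equicontinuous family independent of $\nu'$, and $b\neq0$ is the sum of a subcollection of (\ref{xi}). So the contribution is $o(1)+O(\eta)$ as $\nu'\to\infty$.

We fix $\nu'$ large and then take $\eta$ small. This completes the proof.
\end{proof}

With Propositions \ref{propB} and \ref{propC}, Theorem \ref{main} follows.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $K=\T\setminus\mathcal O$. A multiplier for $K$ is also one for a closed neighborhood $K'$ of $K$. Choose a Gevrey cutoff $a$ satisfying (\ref{Gev}), supported in $\mathcal O$ and equal to one outside $K'$, and apply part (i). Conversely, if $a$ is compactly supported in $\mathcal O$, then $K\subset\intr Z$, and part (ii) applies unless $K$ has a multiplier.
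\end{proof}

\bigskip

\section{Examples}\label{sec-ex}

\subsection{Damping on three walls}
Suppose that $a>0$ on the three tori $\{x_i=0\}$. Then $Z$ is a compact subset of the open cube $(0,2\pi)^3$, and a field equal to $x$ near $Z$ is a multiplier. So $a$ is uniformly stabilizing, however thin its support is.

\subsection{Damping outside a thin net}
At the other extreme, the damping may be arbitrarily strong outside a set of arbitrarily small volume and still fail. Let
\begin{align*}
k_1=(1,1,1),\quad k_2=(1,-1,-1),\quad k_3=(-1,1,-1),\quad k_4=(-1,-1,1),
\end{align*}
and let $\Gamma\subset\T$ be the union of the segments $\{tk_j:0\leq t\leq\pi\}$.

\begin{proposition}
There is a neighborhood $U$ of $\Gamma$ such that every damping which satisfies (\ref{Gev}), vanishes near $\Gamma$, and is positive outside $U$ satisfies the GCC but is not uniformly stabilizing.
\end{proposition}

\begin{proof}
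All four segments join $0$ to $x_*=(\pi,\pi,\pi)$, and $\sum k_j=0$. So, for every $X$,
\begin{align*}
\sum_j\int_0^\pi\nabla X(tk_j)(k_j,k_j)\,dt=\sum_jk_j\cdot\big(X(x_*)-X(0)\big)=0.
\end{align*}
Hence $\Gamma$ has no multiplier, and Theorem \ref{main}(ii) applies. The closed geodesic containing the $j$th segment has length $2\sqrt3\pi$ and passes through $-\frac\pi2k_j\notin\Gamma$. Thus no geodesic of this length lies in $\Gamma$. By compactness, none lies in a small neighborhood $U$.
\end{proof}

In particular, the two constants in the theorem of Joly and Laurent cannot both be independent of the energy.

\subsection{Damping on disjoint balls}
The next obstruction holds regardless of the number, sizes and positions of the balls.

\begin{proposition}
If $a$ satisfies (\ref{Gev}) and is supported in finitely many disjoint closed balls embedded in $\T$, then $a$ is not uniformly stabilizing.
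\end{proposition}

\begin{proof}
Enlarge the balls slightly, keeping them disjoint, and let $K$ be the complement of their interiors. Let $c_i$ and $r_i$ be the centers and radii of all their lifts to $\R^3$. The function
\begin{align*}
\Psi(x)=\frac12|x|^2-\frac12\min_i\big(|x-c_i|^2-r_i^2\big)
\end{align*}
is a maximum of affine functions, and it is affine near each ball. After mollification, $\Psi$ is smooth and convex, it is affine on each ball, and $\Psi-\frac12|x|^2$ is periodic. The cofactor matrix $S$ of $\nabla^2\Psi$ is then periodic, positive semidefinite and divergence free (cf.\ \cite{Ser}), and it is supported in $K$. It is nonzero at a minimum point of $\Psi-\frac12|x|^2$. Since $\int S:\nabla X\,dx=0$ for all $X$, the set $K$ has no multiplier.
\end{proof}

\bigskip

\section{Discussion}\label{sec-dis}
The remarks in this section are informal. At bounded energy, a wave of high frequency has small amplitude and follows a straight line, so the GCC governs the decay. At frequency $\lambda$ and energy of order $\lambda^3$, wave packets which cross can change their directions completely. Our construction indicates that local conservation of energy and momentum is then the only constraint on their motion. A multiplier identity is the momentum balance tested against a vector field, which explains why it gives the sharp condition.

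Some questions remain. We use (\ref{Gev}) only to exclude low frequencies in Proposition \ref{propC}, and we expect that smoothness is enough. The borderline case mentioned after Theorem \ref{main} would require collisions at points where $a$ is small but not zero. Our limits are taken one after another, so they do not tell how fast the decay time grows with the energy. Finally, it would be interesting to treat curved manifolds and domains with boundary.

\bigskip

\section{Appendix}

\subsection{The proof of Proposition \ref{propB}}
\begin{proof}
Let $V$ be the sum of beams with data $g_i$ and directions $v_i$, and let $A^*$ be a solution on $\mathcal C$ which satisfies (\ref{ret}). Let $m\geq3$ be an odd integer, and let $L$ be large. For each beam we choose $L$ vectors $q_l\in\cL$ with $k^3=1$ and with directions within $1/L$ of $v_i$. Write $\kappa=(\bar\kappa,k^3)$, where $\bar\kappa=(\omega,k^1,k^2)$, and define the \emph{families}
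\begin{align*}
\cK_0=m\,\mathcal C,\qquad\cK_l=\{(n\bar q_l,\pm n):n\text{ odd}\}\quad(l\geq1).
\end{align*}
Each is a spectrum which is invariant under $k^3\mapsto-k^3$. Let $\cK$ be their union.

\smallskip
(1) \emph{Resonances.}
For almost every choice of the $q_l$, the families are disjoint and the following holds. If three elements of $\cK$, not all in one family, have a null sum, then two of them lie in one family and satisfy $\bar\kappa+\bar\kappa'=0$.

Indeed, consider a triple without such a pair. At least two families occur, and each makes a nonzero contribution to the sum of the $\bar\kappa$. So this sum is $n\bar q_l+p$ for some $l\geq1$ and $n\neq0$, where $p$ does not depend on $q_l$ and is nonzero for almost every choice of the other vectors. Let $\bar Q$ be the restriction of $Q$ to the first three coordinates. On the hyperboloid $\bar Q(\bar q_l)=1$, the function
\begin{align*}
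\bar Q(n\bar q_l+p)=n^2+2n\langle\bar q_l,p\rangle+\bar Q(p)
\end{align*}
is analytic and not constant. Hence it is almost never the square of an integer. There are countably many triples, so the assertion follows.

If $\bar\kappa+\bar\kappa'=0$, then either $\kappa+\kappa'=0$ or $\kappa+\kappa'=2k^3\mathbf e$. In the second case, the sum with a third vector $\kappa''$ is null only if its last coordinate is $-k^3$, and the sum is then the reflection of $\kappa''$. In particular, $\cK$ is a spectrum. For $\kappa\in\cK_l$, $l\geq0$, the cubic sum in (\ref{prof}) consists of:
\begin{itemize}
\item the products within $\cK_l$;
\item the term $3\big(\sum_{\kappa'\notin\cK_l}|A_{\kappa'}|^2\big)A_\kappa$, which acts as a real potential;
\item \emph{reflection terms}, coming from pairs of the second type in other families.
\end{itemize}
Call the components $\pm q_l$ \emph{principal}. A pair of the second type in $\cK_l$, $l\geq1$, has at most one principal member. A pair of the second type in $\cK_0$ acts only on components with $|k^3|\geq m$, which are not principal.

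\smallskip
(2) \emph{Estimates.}
We solve (\ref{prof}) on $\cK$ with $V=0$ and
\begin{align*}
A_{m\kappa}(0)=m^{1/2}A^*_\kappa(0)\quad(\kappa\in\mathcal C),\qquad A_{\pm q_l}(0)=\Big(\frac{mg_i}{6L}\Big)^{1/2},
\end{align*}
all other components being zero. Let $b_l$ solve $(\partial_t+\theta_{q_l}\cdot\nabla+a/2)b_l=0$ with $b_l(0)=A_{q_l}(0)$. Put $A'_\kappa=m^{-1/2}A_{m\kappa}$ and
\begin{align*}
\rho(t)=\max_{l\geq1}\Big(\big\||A_{q_l}|-b_l\big\|_\infty+\sum_{\kappa\in\cK_l\setminus\{\pm q_l\}}\|A_\kappa\|_\infty\Big).
\end{align*}
Consider a time interval on which $\|A'-A^*\|\leq1$ and $\rho\leq L^{-1/2}$. Constants may depend on $m$ but not on $L$. In a family $\cK_l$, $l\geq1$, the internal products are $O(L^{-3/2})$, and the real potential does not affect moduli. By the last observations in step (1), the reflection terms are bounded by
\begin{align*}
C\big(L\cdot L^{-1/2}\rho\big)L^{-1/2}+C\rho\leq C\rho.
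\end{align*}
Hence $\rho\leq CL^{-3/2}$ by Gronwall's inequality. It follows that, uniformly as $L\to\infty$,
\begin{align*}
3\sum_{\kappa'\notin\cK_0}|A_{\kappa'}|^2=6\sum_lb_l^2+O(L^{-1})\to mV,
\end{align*}
and that the reflection terms acting on $\cK_0$ are $O(L^{-1})$. Thus $A'$ solves (\ref{prof}) on $\mathcal C$, with the potential $V$, up to a defect $o(1)$. By Lemma \ref{lem-st}, $A'-A^*=o(1)$. This improves both assumed bounds. So, for large $L$, the solution exists on $[0,T]$, and $A'\to A^*$.

Finally, $\cH(A(0))\leq m^3\cH(A^*(0))+C'm$, with $C'$ independent of $m$ and of large $L$, while $\liminf_{L\to\infty}\cH(A(T))\geq m^3\cH(A^*(T))$. Choosing $m$ large and then $L$ large, we obtain (\ref{ret}).
\end{proof}

\smallskip

\subsection{The proof of Proposition \ref{propC}}
\begin{proof}
Let $A$ solve (\ref{prof}) with $V=0$ and satisfy (\ref{ret}). By Lemma \ref{lem-st}, we may assume that the finitely many nonzero $A_\kappa(0)$ are trigonometric polynomials. The inequality $\|fg\|_{C^2}\leq C(\|f\|_{C^2}\|g\|_\infty+\|f\|_\infty\|g\|_{C^2})$ and Gronwall's inequality show that $A$ is continuous on $[0,T]$ with values in $\ell^1(\cK;C^2(\T))$. In dimension three, the $C^2$ norm controls the Wiener norm $\|f\|_0=\sum|\hat f(n)|$.

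By Dirichlet's approximation theorem, there is a sequence of integers $\lambda\to\infty$ along which $\operatorname{dist}(\lambda k,\Z^3)\to0$ for each $(\omega,k)$ in the group generated by $\cK$. Let $n_\lambda(k)$ be a lattice point nearest to $\lambda k$, with $n_\lambda(-k)=-n_\lambda(k)$. Its third coordinate is $\lambda k^3$. Any fixed additive relation between the vectors $k$ holds for the $n_\lambda(k)$ once $\lambda$ is large. Define
\begin{align*}
\psi^a=2\sum_{\kappa\in\cK,\ \omega>0}A_\kappa(t,x)\,e^{i(n_\lambda(k)\cdot x-\lambda\omega t)}.
\end{align*}

Let $\Omega$ be the Fourier multiplier $\Omega(n)=\max\{(1+|n|^2)^{1/2},\lambda^{1/2}\}$, and let $\Pi$ be the projection onto $|n|\geq\lambda/2$. For a solution of (\ref{NLW}), the function $\psi=\lambda^{-1/2}(u+i\Omega^{-1}u_t)$ satisfies
\begin{align*}
\psi_t+i\Omega\psi=\mathcal F(\psi)+\mathcal G(\psi),
\end{align*}
where
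\begin{align*}
\mathcal F(\psi)&=-i\Omega^{-1}(a\,\Omega\im\psi)-i\lambda\Omega^{-1}\Pi(\re\psi)^3,\\
\mathcal G(\psi)&=-i\lambda\Omega^{-1}(1-\Pi)(\re\psi)^3+i\Omega^{-1}(\Omega^2-1+\Delta)\re\psi.
\end{align*}
Both multipliers in $\mathcal G$ are bounded by $\lambda^{1/2}$ and supported in $|n|<\lambda/2$. We take the smooth solution with $\psi(0)=\psi^a(0)$. Let $R$, independent of $\lambda$, exceed $\sup_t\|\psi^a\|_0+1$. We work on the maximal subinterval $[0,T']$ of $[0,T]$ on which $\|\psi\|_0\leq R$.

\smallskip
(1) \emph{The low frequencies are negligible.}
Let $w(n)=\operatorname{dist}(n^3,\lambda(2\Z+1))^\gamma$, where $n^3$ is the third coordinate of $n$. For $0\leq r\leq\frac12$ set
\begin{align*}
\|f\|_r=\sum e^{rw(n)}|\hat f(n)|,\qquad\|f\|'_r=\sum w(n)e^{rw(n)}|\hat f(n)|.
\end{align*}
A sum of three odd integers is odd, so $w(n+n'+n'')\leq w(n)+w(n')+w(n'')$. Together with $e^x\leq1+xe^x$, this gives
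\begin{align*}
\|f^3\|_r\leq\|f\|_r^3,\qquad\|f^3\|_r'\leq3\|f\|_r^2\|f\|'_r,\qquad\|f^3\|_r\leq\|f\|_0^3+3r\|f\|_r^2\|f\|_r'.
\end{align*}
Also $w(n+n')\leq w(n)+|n'|^\gamma$ and $\Omega(n)\leq(1+|n'|)\Omega(n+n')$. So (\ref{Gev}) implies $\|\Omega^{-1}(a\Omega f)\|_r\leq C_a\|f\|_r$, with $C_a$ independent of $\lambda$. Finally, $w(n)\geq(\lambda/2)^\gamma$ for $|n|<\lambda/2$. Therefore, for $r=r(t)$,
\begin{align*}
\frac{d}{dt}\|\psi\|_r\leq C_a\|\psi\|_r+2R^3+\Big[r'+6r\|\psi\|_r^2+2\lambda^{\frac12-\gamma}\big(3\|\psi\|_r^2+1\big)\Big]\|\psi\|'_r.
\end{align*}
The norm $\|\psi(0)\|_{1/2}$ is bounded independently of $\lambda$. Fix a constant $M$ which exceeds $(\|\psi(0)\|_{1/2}+2R^3T)e^{C_aT}$ for all $\lambda$, and put $r(t)=\frac12e^{-7M^2t}$. Since $\gamma>\frac12$, for large $\lambda$ the bracket is negative as long as $\|\psi\|_r\leq M$. Hence $\|\psi\|_r\leq M$ on $[0,T']$, and
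\begin{align}\label{low}
\|\mathcal G(\psi)\|_0\leq\lambda^{1/2}(M^3+M)\exp\big(-r(T)(\lambda/2)^\gamma\big)\to0.
\end{align}

\smallskip
(2) \emph{Convergence.}
We claim that, uniformly on $[0,T]$,
\begin{align}\label{cons}
\Big\|\psi^a(t)-e^{-it\Omega}\psi^a(0)-\int_0^te^{-i(t-t')\Omega}\mathcal F(\psi^a(t'))\,dt'\Big\|_0\to0.
\end{align}
Express $A(t)$ by Duhamel's formula for $\partial_t+\theta_\kappa\cdot\nabla$, and expand everything in the elements of $\cK$ and in Fourier series. The resulting series are dominated by summable ones independent of $\lambda$, because $\lambda\Omega^{-1}\Pi\leq2$. So it suffices to pass to the limit term by term.

For fixed $\xi\in\Z^3$ and fixed $k$ with $k^3$ odd, we have $|k|\geq1$ and
\begin{align*}
\Omega(n_\lambda(k)+\xi)=\lambda|k|+\frac k{|k|}\cdot\xi+o(1).
\end{align*}
Note that $\re\psi^a=\sum_{\kappa\in\cK}A_\kappa e^{i(n_\lambda(k)\cdot x-\lambda\omega t)}$ and $-i\im\psi^a=\frac12(\overline{\psi^a}-\psi^a)$. A term of $\mathcal F(\psi^a)$ with total vector $(\omega,k)$ and $\omega\neq|k|$ contributes $o(1)$, by the Riemann--Lebesgue lemma. If $\omega=|k|$, then $(\omega,k)\in\cK$. These terms converge to the damping and cubic terms of (\ref{prof}) for $2A_\kappa$, and so they cancel with the corresponding terms of $\psi^a(t)$. This proves (\ref{cons}).

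The map $\mathcal F$ is Lipschitz on balls of the Wiener algebra, uniformly in $\lambda$. By (\ref{low}), (\ref{cons}) and Gronwall's inequality, $\|\psi-\psi^a\|_0\to0$ uniformly on $[0,T']$. In particular, $T'=T$ for large $\lambda$.

\smallskip
(3) \emph{The energy.}
At $t=0$ the quartic part of the energy is $O(\lambda^2)$, and
\begin{align*}
E(0)=\frac\lambda2\|\Omega\psi^a(0)\|_{L^2}^2+O(\lambda^2)=2\lambda^3\big(\cH(A(0))+o(1)\big).
\end{align*}
At $t=T$ we have $E(T)\geq\frac\lambda2\|\Omega\Pi\psi(T)\|_{L^2}^2$. For each $\kappa\in\cK$ with $\omega>0$ and each $\xi\in\Z^3$, the modulus of $\hat\psi(T,n_\lambda(k)+\xi)$ tends to $2|\hat A_\kappa(T,\xi)|$. Keeping finitely many of these coefficients and then exhausting them, we get
\begin{align*}
\liminf_{\lambda\to\infty}\lambda^{-3}E(T)\geq2\cH(A(T)).
\end{align*}
By (\ref{ret}), we conclude that $E(T)>(1-\varepsilon)E(0)$ for large $\lambda$.
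\end{proof}

\end{document}
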